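\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=15cm,hcentering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\XX}{\mathcal X}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\Rea}{Re}

\title[Crystallization of the vortex lattice]{Crystallization of the Vortex Lattice and the Second-Order Energy of Rotating Bose--Einstein Condensates}
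\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ground states of a rapidly rotating planar Bose--Einstein condensate in a harmonic trap are single triangular crystals. Let $R\to\infty$ be the radius of the condensate, in units in which each vortex occupies unit area. The density of every Gross--Pitaevskii minimizer is uniformly within $O(R^{-1/2}\log R)$ of the Thomas--Fermi profile multiplied by the density of one Abrikosov lattice. Outside a boundary layer of width $O(R^{1/2}\log R)$, the vortices are simple and correspond one to one to the sites of that lattice. We also compute the term of the energy that follows the Thomas--Fermi term, and we prove a quadratic stability inequality.

The proof starts from the sharp Gaussian minorant of OpenAI, with the strict remainders recorded by Cheng. Two Liouville theorems turn it into a local stability estimate whose constant does not depend on the size of the system. An exact splitting of the energy and geometric rigidity then give long-range order.
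\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove that the vortices of a rapidly rotating planar condensate form one triangular crystal. The crystal has no vacancies, dislocations or grain boundaries. It keeps its orientation and its position across the condensate, up to a thin layer at the edge. We also determine the next term in the expansion of the ground state energy.

The model is the one studied by Di Fratta and Slastikov \cite{DFS}. For $\Omega\in(0,1)$, the energy
\begin{equation}\label{eq:GP}
E^{\rm GP}_\Omega(\Psi)=\int_{\R^2}|\nabla\Psi-i\Omega y^\perp\Psi|^2+(1-\Omega^2)|y|^2|\Psi|^2+|\Psi|^4\,dy
\end{equation}
is minimized on the unit sphere of $L^2$ within $\Sigma=\{\Psi\in H^1(\R^2;\C):|y|\Psi\in L^2\}$. Let $\Lambda\subset\C$ be the triangular lattice of covolume one, and set
\[
b=\sum_{\lambda\in\Lambda}e^{-\pi|\lambda|^2}\simeq1.1596 .
\]
By \cite[Corollary 2.5]{DFS}, as $\Omega\uparrow1$,
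\begin{equation}\label{eq:DFS}
\min E^{\rm GP}_\Omega=2\Omega+\frac43\sqrt{\frac{2b}\pi}\,(1-\Omega)^{1/2}+o\big((1-\Omega)^{1/2}\big),
\end{equation}
and the rescaled densities converge weakly to the Thomas--Fermi profile. The arrangement of the vortices is left open there.

\subsection{Vortices and the crystallization problem}
A vortex is a zero of the wave function. We call it \emph{simple} if the differential is invertible there and the degree is one. In units with one vortex per unit area, the condensate fills a disk of radius $R$ comparable to $(1-\Omega)^{-1/4}$. The Thomas--Fermi energy is then of order $R^2$, and the error in \eqref{eq:DFS} is $o(R^2)$.

This accuracy says little about the vortices, since a single point defect is expected to cost an energy of order one. To show that there is no defect, we have to know the energy up to $o(1)$.

\subsection{The crystal and its energy}
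We reach this accuracy. With
\begin{equation}\label{eq:sigma}
\sigma=\frac1{4\pi}\sum_{n\ge1}\frac{\pi^n}{n\cdot n!}\Big|\sum_{\lambda\in\Lambda}\lambda^ne^{-\pi|\lambda|^2}\Big|^2\simeq1.03\cdot10^{-3},
\end{equation}
we show that
\begin{equation}\label{eq:expansion}
\min E^{\rm GP}_\Omega=2\Omega+\frac43\sqrt{\frac{2b}\pi}\,(1-\Omega)^{1/2}-\frac{4\sigma}b(1-\Omega)+O\big((1-\Omega)^{5/4}|\log(1-\Omega)|\big).
\end{equation}
The new term is due entirely to the higher Landau levels. In the rescaled variables, every minimizer $u$ satisfies
\[
\sup_{x\in\R^2}\Big||u(x)|^2-\big(1-|x|^2/R^2\big)_+|U(x)|^2\Big|\le C\,\frac{\log R}{\sqrt R},
\]
where $U$ is one triangular Abrikosov state. The zeros of $u$ are matched with those of $U$ in Theorem~\ref{thm:crystal}.

Our results rest on one computer-assisted input from recent preprints, stated as Theorem~\ref{thm:ext}. We do not describe the vortices in the boundary layer or the phase of $u$. We do not claim that the rates in $R$ are optimal.

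\subsection{Previous results}
The problem goes back to Abrikosov \cite{Abr}. Among lattices, the triangular one is optimal by Montgomery's theorem \cite{Mon}. Aftalion, Blanc and Nier \cite{ABN} obtained the upper bound with constant $b$ by projecting a modulated theta function, and we use their trial state. Nguyen and Rougerie \cite{NR} proved Thomas--Fermi asymptotics with an implicit constant. Di Fratta and Slastikov \cite{DFS} proved a $\Gamma$-limit and identified the constant by applying the Gaussian minorant of \cite{Atomic} to the overlaps of magnetic translates. That application is also our starting point.

The closest work on the structure of minimizers is by Cheng \cite{Cheng}, for the problem without a trap. Cheng obtains the periodic lower bound independently, classifies the equality cases on magnetic tori, and finds the sharp boundary error on disks. The stability constants for the field in \cite{Cheng} degenerate as the torus grows. On large tori, local triangular order is proved there under an additional assumption, and examples show that a vanishing deficit per unit area does not force a single crystal. Corollary~\ref{cor:torus} gives local order on all tori with no additional assumption. The combination of integer shells, rank one and the Eisenstein norm appears in Cheng's classification, which works with a finite Weyl system. In Theorem~\ref{thm:liouville} no period is given, and the main step is to produce one.

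The Hessian and the linear stability of the lattice are studied in \cite{Nier,GST}. Formal corrections from higher Landau levels are known in superconductivity \cite{LR}. Our local estimate uses a compactness argument in the manner of Bianchi and Egnell \cite{BE}. Dividing out the profile is an idea of Lassoued and Mironescu \cite{LM}. Geometric rigidity \cite{FJM} was used for particle crystals by Theil \cite{Theil}. Muratov and Simon \cite{MS} have announced rigidity results for logarithmic point charges on tori, which is a different model.

\smallskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:main} states the results, and Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:liouville} proves the Liouville theorems, and Section~\ref{sec:stab} deduces local and global order from them. Section~\ref{sec:energy} splits the energy in the lowest Landau level. Section~\ref{sec:min} adds the higher levels and concludes.

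\section{Main results}\label{sec:main}

\subsection{Notation}
We identify $\R^2$ with $\C$ and write $Jx=x^\perp=ix$, $x\wedge y=Jx\cdot y$ and $\jb x=1+|x|$. The inner product of $L^2(\R^2)$ is conjugate-linear in the first variable, and $\hat f(k)=\int fe^{-2\pi ik\cdot x}dx$. The inverse transform is $\check f$. We set
\[
G(k)=e^{-\pi|k|^2},\qquad Q(k)=\tfrac{\sqrt3}2|k|^2,\qquad B(k,k')=\sqrt3\,k\cdot k'.
\]
Then $Q(k+k')=Q(k)+B(k,k')+Q(k')$. The forms $Q$ and $B$ take integer values on $\Lambda$. The dual lattice is $J\Lambda$, and $\sqrt3J\Lambda\subset\Lambda$.

Constants $c,C>0$, and those implied by $\lesssim$, do not depend on $R$ or on the wave function. We always assume that $R$ is larger than an absolute constant, and we put
\[
\vartheta=R^{-1}\log R .
\]

\subsection{Rescaling and the lowest Landau level}
Let $A=2\partial_{\bar z}+\pi z$. The lowest Landau level $\LL$ is the space of solutions of $Au=0$ of at most polynomial growth. Its elements have the form $e^{-\pi|z|^2/2}f(z)$ with $f$ entire. The set $\MM$ of \emph{Abrikosov states} consists of those $U\in\LL$ whose density $|U|^2$ has mean one and is periodic with respect to a rotated copy of $\Lambda$.

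Define
\[
R^4=\frac{4b\,\Omega^2}{\pi^3(1-\Omega^2)},\qquad M=\frac{\pi R^2}2,\qquad
\Psi(y)=\Big(\frac\Omega{\pi M}\Big)^{1/2}u\big(\sqrt{\Omega/\pi}\,y\big).
\]
Since $\|(\nabla-i\pi x^\perp)u\|_2^2=\|Au\|_2^2+2\pi\|u\|_2^2$, the constraint becomes $\|u\|_2^2=M$, and
\begin{equation}\label{eq:scaling}
E^{\rm GP}_\Omega(\Psi)=2\Omega+\frac{1-\Omega^2}{b\,\Omega}E_R(u),\qquad
E_R(u)=M\|Au\|_2^2+\frac{2b}{R^2}\int|x|^2|u|^2+\int|u|^4 .
\end{equation}
The \emph{full problem} is to minimize $E_R$ over $u\in\Sigma$ with $\|u\|_2^2=M$. The \emph{restricted problem} also requires $u\in\LL$. Both have minimizers, by the direct method. The Thomas--Fermi profile is
\[
\rho_*(x)=(1-|x|^2/R^2)_+,\qquad\int\rho_*=M .
\]

\subsection{Energy, crystallization and stability}

\begin{theorem}[Second-order energy]\label{thm:energy}
The minimum of the full problem is $\frac{2\pi}3bR^2-2\sigma+O(\vartheta)$. The minimum of the restricted problem is $\frac{2\pi}3bR^2+O(\vartheta)$.
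\end{theorem}

\begin{theorem}[Crystallization]\label{thm:crystal}
There are constants $C,C_1$ with the following property. For every minimizer $u$ of either problem there is $U\in\MM$ such that:
\begin{enumerate}
\item \emph{Density.} $\big||u|^2-\rho_*|U|^2\big|\le CR^{-1/2}\log R$ on $\R^2$.
\item \emph{Vortices.} Let $\kappa(x)=\log R/(\rho_*(x)\sqrt R)$ and $\mathcal O=\{x\in B_R:\kappa(x)\le1/C_1\}$. If $z\in\mathcal O$ is a zero of $U$, then $u$ has exactly one zero in $B(z,1/2)$. This zero is simple and lies within $C\kappa(z)$ of $z$. Conversely, every zero $x\in\mathcal O$ of $u$ lies within $C\kappa(x)$ of a zero of $U$.
\end{enumerate}
\end{theorem}

The zeros of $U$ form a rotated and translated copy of $\Lambda$. The set $\mathcal O$ is a disk of radius $R-O(\sqrt R\log R)$.

\begin{theorem}[Stability]\label{thm:stab}
For every competitor $u$ in either problem there is $U\in\MM$ such that
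\[
\frac1{R^2}\int\big(|u|^2-\rho_*|U|^2\big)^2\le C\big(E_R(u)-\min E_R+\vartheta\big),
\]
where the minimum is that of the same problem.
\end{theorem}

These theorems are proved in Section~\ref{sec:min}. Substituting them into \eqref{eq:scaling} gives the following statement.

\begin{corollary}[Original variables]
The expansion \eqref{eq:expansion} holds. For minimizers of \eqref{eq:GP}, the error in Theorem~\ref{thm:crystal}(1) is $O((1-\Omega)^{1/8}|\log(1-\Omega)|)$. For every family with energy $\min E^{\rm GP}_\Omega+o(1-\Omega)$, the left side in Theorem~\ref{thm:stab} tends to zero.
\end{corollary}

\section{Analytical preliminaries}\label{sec:prelim}

\subsection{Magnetic translations and overlaps}
We first recall classical facts; see \cite[Chapter 1]{Fol} and \cite{ABN}. Put
\[
T_au(x)=e^{i\pi a\wedge x}u(x-a),\qquad u_x=T_{-x}u,\qquad\tau_k=T_{Jk}.
\]
These operators commute with $A$. They also commute with the orthogonal projection $P$ onto $\LL\cap L^2$, whose kernel $e^{i\pi y\wedge x}e^{-\pi|x-y|^2/2}$ reproduces every element of $\LL$. Moreover,
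\begin{equation}\label{eq:weyl}
\tau_k\tau_l=e^{i\pi k\wedge l}\tau_{k+l},\qquad Pe^{-2\pi ik\cdot x}P=G(k)^{1/2}\tau_kP .
\end{equation}
For $u\in\LL$, holomorphy gives
\begin{equation}\label{eq:submean}
|u(x)|\lesssim\|u\|_{L^2(B(x,1))},\qquad\|u_x\|_{C^1(B_1)}\lesssim\|u\|_{L^2(B(x,2))}.
\end{equation}
Hence a sequence in $\LL$ with a common polynomial bound has a locally uniformly convergent subsequence.

For $u,v\in\LL\cap L^2$ define the \emph{overlaps} $a_{v,u}(k)=\ip v{\tau_ku}$ and $a_u=a_{u,u}$. By \eqref{eq:weyl}, the Fourier transform of $\bar vu$ is $G^{1/2}a_{v,u}$. For $\zeta\in\mathcal S(\R^2)$, the operator $K_\zeta=\int\zeta(k)\tau_kP\,dk$ has the kernel
\begin{equation}\label{eq:kernel}
K_\zeta(y,y')=e^{i\pi y'\wedge y}\int\zeta(k)\,e^{-\pi|y-y'-Jk|^2/2}e^{-i\pi k\cdot(y+y')}dk .
\end{equation}
This kernel is a Schwartz function and depends continuously on $\zeta$. So $\int\zeta a_{v,u}=\iint\bar v(y)K_\zeta(y,y')u(y')$ defines a tempered distribution $a_{v,u}$ for all $u,v\in\LL$. Identities for overlaps pass from $\LL\cap L^2$ to $\LL$ through the approximations $P(\mathbf1_{B_n}u)$.

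The next lemma expresses the fact that $u\otimes\bar u$ has rank one. Its case $K=0$ is the self-duality used in \cite{DFS,Cheng}. We will need every $K$ in Theorem~\ref{thm:liouville}.

\begin{lemma}[Rank-one identity]\label{lem:rank}
For $u\in\LL$, the distribution $\Pi(K,r)=a_u(K/2+r)\,a_u(K/2-r)$ on $\R^4$ satisfies
\[
\Pi(K,r)=\int e^{2\pi ir\wedge r'}\,\Pi(K,r')\,dr' .
\]
If $u\in\LL\cap L^2$ and $f\in\mathcal S$ is radial, then $\int f|a_u|^2=\int\hat f|a_u|^2$.
\end{lemma}

\begin{proof}
We may assume $u\in L^2$. Moyal's identity reads $\int a_{v,w}\overline{a_{v',w'}}\,dr'=\ip v{v'}\ip{w'}w$. Apply it with $k=K/2+r$ and
\[
(v,w,v',w')=(u,\ \tau_{K/2}u,\ \tau_ku,\ \tau_{k-K/2}u).
\]
By \eqref{eq:weyl}, the integrand is $e^{-i\pi k\wedge K/2}e^{2\pi ir\wedge r'}\Pi(K,r')$, and the right side is $e^{-i\pi k\wedge K/2}\Pi(K,r)$. For the last claim take $K=0$ and use $a_u(-r)=\overline{a_u(r)}$.
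\end{proof}

\subsection{Local forms}
A \emph{local form of degree $2j$} is an expression
\[
\ZZ[u](x)=\int\prod_{i=1}^j\overline{u_x(y_i)}\,u_x(y_i')\,d\mathsf m(y,y'),
\]
where $\mathsf m$ is a complex measure whose total variation has finite moments of all orders. Vector-valued forms are allowed. Products of local forms, and their convolutions with Schwartz functions, are again local forms.

For $\zeta\in\mathcal S(\R^2)$ and $\Theta\in\mathcal S(\R^4)$ we set
\begin{align*}
W_\zeta[u](x)&=\int\zeta(k)a_u(k)e^{2\pi ik\cdot x}dk=\iint\overline{u_x(y)}K_\zeta(y,y')u_x(y'),\\
\ZZ_\Theta[u](x)&=\iint\Theta(k,k')a_u(k)a_u(k')e^{2\pi i(k+k')\cdot x}dk\,dk' .
\end{align*}
These are local forms of degrees two and four; for the second, apply \eqref{eq:kernel} in each variable. We abbreviate $\zeta_j=\partial_j\zeta/(2\pi i)$.

The following identity will serve both to remove the Thomas--Fermi profile and to analyze the trial state.

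\begin{lemma}[Modulation]\label{lem:mod}
Let $u\in\LL$, and let $\beta$ be real, bounded and continuous, with $\beta^2$ differentiable at $x$. Put
\[
r_x(y,y')=\beta(x+y)\beta(x+y')-\beta(x)^2-\nabla(\beta^2)(x)\cdot\frac{y+y'}2 .
\]
Then, at the point $x$,
\[
W_\zeta[P(\beta u)]=\beta^2W_\zeta[u]+\sum_j\partial_j(\beta^2)W_{\zeta_j}[u]+\iint r_x(y,y')\,\overline{u_x(y)}K_\zeta(y,y')u_x(y') .
\]
\end{lemma}

\begin{proof}
Since $K_\zeta=PK_\zeta P$, the left side is $\iint\beta(x+y)\beta(x+y')\overline{u_x}K_\zeta u_x$. It remains to identify the linear term. Let $\mathsf Y_j=Py_jP$. By \eqref{eq:weyl}, $-2\pi i\mathsf Y_j=\partial_{l_j}\tau_lP$ at $l=0$. Differentiating $\tau_l\tau_k+\tau_k\tau_l=2\cos(\pi l\wedge k)\tau_{k+l}$ at $l=0$ gives
\[
\tfrac12(\mathsf Y_j\tau_k+\tau_k\mathsf Y_j)=-(2\pi i)^{-1}\partial_{k_j}\tau_kP .
\]
Integration against $\zeta$ yields $\frac12(\mathsf Y_jK_\zeta+K_\zeta\mathsf Y_j)=K_{\zeta_j}$.
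\end{proof}

\subsection{The manifold of Abrikosov states}
If $0\ne u\in\LL$ and $\gamma$ is a period of $|u|$, then $T_\gamma u$ is a unimodular multiple of $u$, because the two entire factors have the same modulus. For a period lattice of covolume one, these multipliers determine $u$ up to a constant, and $u$ is a theta function with one simple zero per cell. Magnetic translations act transitively on the possible multipliers; see \cite{ABN} and \cite[Section 3.2]{Cheng}. Thus $\MM$ is a single orbit of the four-dimensional Lie group $\mathfrak G$ generated by constant phases, magnetic translations and rotations.

Let $U\in\MM$, and let $\Lambda_U$ be the dual of its period lattice. Then $\tau_\lambda U=\chi(\lambda)U$ for $\lambda\in\Lambda_U$, with $|\chi|=1$. By \eqref{eq:weyl}, for $v\in\LL$,
\begin{equation}\label{eq:quasi}
a_{U,v}(k+\lambda)=\chi(\lambda)e^{-i\pi\lambda\wedge k}a_{U,v}(k),\qquad
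a_{v,U}(k+\lambda)=\chi(\lambda)e^{i\pi\lambda\wedge k}a_{v,U}(k).
\end{equation}
It follows that $a_U=\sum_{\Lambda_U}\chi(\lambda)\delta_\lambda$. For every local form, $\ZZ[U]$ has the periods of $|U|$. In particular,
\begin{equation}\label{eq:means}
W_\zeta[U]=0\ \text{ if }\zeta|_{\Lambda_U}=0,\qquad\mean\ZZ_\Theta[U]=\sum_{\lambda\in\Lambda_U}\Theta(\lambda,-\lambda).
\end{equation}

\begin{lemma}[Nearby Abrikosov states]\label{lem:manifold}
The set $\MM$ is a compact four-dimensional manifold. Any $U,U'\in\MM$ satisfy $U'=\mathfrak gU$ for some $\mathfrak g\in\mathfrak G$ at distance $\lesssim\|U-U'\|_{L^\infty(B_1)}$ from the identity. Moreover,
\[
|U(y)-U'(y)|\lesssim\jb y^2\|U-U'\|_{L^\infty(B_1)},\qquad y\in\R^2 .
\]
\end{lemma}

\begin{proof}
An element of the stabilizer of $U$ permutes the zeros of $U$, so the stabilizer is discrete. It contains a lattice of magnetic translations with their phases, so it is cocompact. An element of $\LL$ is determined by its restriction to $B_1$. Hence restriction is an injective immersion of a compact manifold into $C(\overline{B_1})$, which gives the claim on $\mathfrak g$. Finally $|\nabla U(y)|\lesssim\jb y$ by \eqref{eq:submean}, so each generator of $\mathfrak G$ maps $U$ to a function that is $O(\jb y^2)$.
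\end{proof}

\subsection{The external Gaussian minorant}

\begin{theorem}[{\cite{Atomic}, in the form of \cite[Proposition 4.3]{Cheng}}]\label{thm:ext}
There are a real radial $g\in\mathcal S(\R^2)$, a constant $a_0>0$ and a set $\mathcal N$ of positive integers such that $g=G$ on $\Lambda\setminus\{0\}$, $\hat g=0$ on $J\Lambda\setminus\{0\}$, and
\[
\min\{G-g,\ \hat g\}\ge a_0\,e^{-17\pi Q/50}\dist(Q,\mathcal N)^2\quad\text{on }\R^2 .
\]
\end{theorem}

With zero on the right, this is \cite[Theorem 1.2]{Atomic}, which is the input of \cite{DFS}. The strict bound is derived in \cite{Cheng} from the computer-assisted estimates in \cite[Proposition 5.1, Lemmas 4.1 and 6.1--6.3, proof of Proposition 6.4]{Atomic}. Those estimates are listed in \cite{Cheng} as Hypothesis 4.2. We take them from these sources and do not reprove them.

Put $h=G-g+\hat g$. Then $h\ge0$, $h+\hat h=2G$, and $h$ vanishes on $\Lambda\setminus\{0\}$. Poisson summation gives $h(0)=b$. By Plancherel's theorem and Lemma~\ref{lem:rank},
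\begin{equation}\label{eq:quartic}
\int|p|^4=\int G|a_p|^2=\int h|a_p|^2,\qquad p\in\LL\cap L^2 .
\end{equation}
The next lemma splits $h$ into a part that measures the averaged density and a part that measures the failure to be a lattice.

\begin{lemma}[Splitting of the minorant]\label{lem:split}
There are real radial Schwartz functions $\varphi\ge0$, $m>0$ and $s$ such that $\int\varphi=1$, $\varphi>0$ on $\overline{B_3}$, $\supp\hat\varphi\subset\{Q<1\}$, and
\[
h=b\,\hat\varphi^2G+m|S|^2,\qquad S(k)=2\pi i\,s(k)\,k .
\]
The vector-valued function $S$ has the following properties.
\begin{enumerate}
\item It vanishes on every rotated copy $\Lambda'$ of $\Lambda$.
\item If a distribution $a$ satisfies $Sa=0$, then $(e^{2\pi iQ}-1)a=0$.
\item The functions $S_j=\partial_jS/(2\pi i)$ are real and even, and
\[
\sum_{\lambda\in\Lambda'}(m\,S_i\cdot S_j)(\lambda)=\Gamma\delta_{ij},\qquad\Gamma=\frac b2\int|y|^2\varphi .
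\]
\end{enumerate}
\end{lemma}

\begin{proof}
\step{Step 1. The averaging kernel.}
Let $\varphi_1$ be a radial Schwartz probability density with $\varphi_1(0)>0$ and $\supp\hat\varphi_1\subset B_1$. On $B_1$ we have $1-\hat\varphi_1^2\ge c|k|^2$ and $h/G\ge b-C|k|^2$. Take $\varphi=\delta^2\varphi_1(\delta\,\cdot)$ with $\delta$ small. Then $H=h-b\hat\varphi^2G$ vanishes at $0$, is at least $|k|^2G$ on $B_\delta$, and equals $h$ elsewhere.

\step{Step 2. Factorization.}
Write $H=\mathsf H(Q)$, with $\mathsf H$ a Schwartz function on $[0,\infty)$. It has a simple zero at $0$. By Theorem~\ref{thm:ext}, its other zeros are integers and have order exactly two. Choose a smooth $\mathsf s$ with bounded derivatives such that $\mathsf s(t)=\pm(t-n)$ within distance $1/4$ of each positive zero $n$, and $|\mathsf s|\ge1/4$ elsewhere. By Taylor's formula, $\mathsf m_0=\mathsf H/(t\,\mathsf s^2)$ is a positive Schwartz function.

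Choose $t_{j+1}\ge t_j+1$ such that $|\mathsf m_0^{(i)}(t)|\le(1+t)^{-4j}$ for $i\le j$ and $t\ge t_j$. Let $\alpha\ge0$ be smooth with bounded derivatives, increasing to infinity, and at most $j$ on $[0,t_{j+1}]$. For $\mathsf w=(1+t)^{-\alpha(t)}$, both $\mathsf w$ and $\mathsf m_0/\mathsf w^2$ are Schwartz functions. Set $m=(\mathsf m_0/\mathsf w^2)(Q)$, and let $s$ be the positive multiple of $(\mathsf{sw})(Q)$ for which $H=m|S|^2$.

Property (1) is clear. The zeros of $S$ are simple and lie in $\{Q\in\Z\}$. So $e^{2\pi iQ}-1$ is locally a smooth combination of the components of $S$, which gives (2).

\step{Step 3. The lattice sum.}
On $\Lambda'$ we have $\partial_i\partial_jH=8\pi^2mS_i\cdot S_j$. The matrix $\sum_{\Lambda'}\partial_i\partial_jH$ is symmetric and invariant under rotation by $\pi/3$, so it is a multiple of the identity. We compute its trace.

Poisson summation for $\Delta G=(4\pi^2|k|^2-4\pi)G$ gives $8\pi^2\sum|\lambda|^2G(\lambda)=4\pi b$. For $\Delta h$ it gives
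\[
\sum\Delta h(\lambda)=-4\pi^2\sum|\lambda|^2(2G-h)(\lambda)=-4\pi b .
\]
Also $b\,\Delta(\hat\varphi^2G)(0)=-4\pi b-16\pi^2\Gamma$. Hence $\sum\Delta H(\lambda)=16\pi^2\Gamma$, which proves (3).
\end{proof}

We define the \emph{defect field} of $u\in\LL$ by
\[
F(u)=\big(\varphi*|u|^2-1,\ W_{mS}[u]\big).
\]
It vanishes on $\MM$. Note that $\varphi*|u|^2=W_{\zeta^\circ}[u]$ for $\zeta^\circ=\hat\varphi\,G^{1/2}$. The choice of $\varphi$ also gives
\begin{equation}\label{eq:phi}
|u(x)|^2\lesssim(\varphi*|u|^2)(y)\ \text{ for }|x-y|\le2,\qquad
\varphi*\ZZ[U]=\mean\ZZ[U]\ \text{ for }U\in\MM .
\end{equation}

\section{Two Liouville theorems}\label{sec:liouville}

We show that $\MM$ is the whole zero set of $F$ and that this zero set is nondegenerate. Both proofs use an arithmetic remark.

\begin{lemma}\label{lem:arith}
Suppose that $Q(k)$, $Q(k')$ and $6B(k,k')$ are integers and that $k\wedge k'$ is rational. Then $B(k,k')$ and $k\wedge k'$ are integers.
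\end{lemma}

\begin{proof}
Put $x=6B(k,k')$ and $y=6\,k\wedge k'$. Then $x^2+3y^2=144\,Q(k)Q(k')$. Since $y$ is rational and $3y^2\in\Z$, we have $y\in\Z$. Reduction modulo $9$ shows that $3$ divides $x$ and $y$. The two numbers have the same parity. If they were odd, then $x^2+3y^2\equiv4\pmod 8$. So both are divisible by $6$.
\end{proof}

\begin{theorem}[Nonlinear Liouville theorem]\label{thm:liouville}
If $u\in\LL$ and $F(u)=0$, then $u\in\MM$.
\end{theorem}

\begin{proof}
By \eqref{eq:phi}, $u$ is bounded. By Lemma~\ref{lem:split}(2), $a=a_u$ satisfies $e^{2\pi iQ}a=a$. In particular, $Q$ is an integer on $\supp a$.

\step{Step 1. The spectrum generates a discrete group.}
The distribution $\Pi$ of Lemma~\ref{lem:rank} is unchanged by multiplication with $e^{2\pi iQ(K/2\pm r)}$. It is therefore unchanged by multiplication with their quotient $e^{2\pi i\sqrt3K\cdot r}$. By Lemma~\ref{lem:rank}, $\Pi$ is then invariant under the maps
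\[
(K,r)\mapsto(K,\ r\pm\sqrt3JK).
\]
The support of $\Pi$ corresponds to $\supp a\times\supp a$. So for $k,k'\in\supp a$ and $K=k+k'$, the points $k\pm\sqrt3JK$ also lie in $\supp a$. Consequently,
\[
6Q(K)=Q(k+\sqrt3JK)-2Q(k)+Q(k-\sqrt3JK)\in\Z .
\]
Thus $6B(k,k')\in\Z$ on $\supp a$. It follows that $6Q$ is an integer on the group $L$ generated by $\supp a$, so $L$ is discrete.

\step{Step 2. The group is triangular.}
The spectrum of $|u|^2$ lies in $L$. The part of $|u|^2$ with spectrum at one point of $L$ is a bounded function of the form polynomial times exponential. So the polynomial is constant, and $a$ is a sum of point masses. Hence every element of $L^*=\{\gamma:\gamma\cdot L\subset\Z\}$ is a period of $|u|$.

The operators $T_\gamma$, $\gamma\in L^*$, have the common eigenvector $u$. This forces $\gamma\wedge\gamma'\in\Z$ on $L^*$. In particular $L^*$ contains no line. So $L$ is a lattice, and its covolume is $1/N$ for an integer $N$.

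Lemma~\ref{lem:arith} now applies to all $k,k'\in\supp a$. It shows that $k\wedge k'$ and $Q$ take integer values on $L$. Hence $N=1$, and $Q|_L$ is an integral binary form of discriminant $-3$. Its reduced form is $x^2+xy+y^2$. So $L$ and $L^*$ are rotated copies of $\Lambda$. Since $\varphi*|u|^2=1$, we get $u\in\MM$.
\end{proof}

\begin{theorem}[Linear Liouville theorem]\label{thm:linear}
Let $U\in\MM$ and $v\in\LL$. If $\frac d{d\epsilon}F(U+\epsilon v)=0$ at $\epsilon=0$, then $v$ is tangent to $\MM$ at $U$.
\end{theorem}

\begin{proof}
Tangent vectors are solutions. So it suffices to show that the real space of solutions has dimension at most four. We may assume $\Lambda_U=\Lambda$. Put $\beta=a_{U,v}$ and $\beta^\sharp=a_{v,U}$, so that $\beta^\sharp(k)=\overline{\beta(-k)}$.

The hypothesis implies that $\alpha=\beta+\beta^\sharp$ vanishes near $0$ and that $(e^{2\pi iQ}-1)\alpha=0$. By \eqref{eq:quasi},
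\begin{equation}\label{eq:alpha}
\alpha(k+\lambda)=\chi(\lambda)e^{-i\pi\lambda\wedge k}\big(\beta+e^{2\pi i\lambda\wedge k}\beta^\sharp\big)(k),\qquad\lambda\in\Lambda .
\end{equation}

\step{Step 1. The support of $\beta$ lies in $\Lambda$.}
Let $k_0\in\supp\beta\setminus\Lambda$, and put $I=\{\lambda\in\Lambda:Q(k_0+\lambda)\notin\Z\}$. For $\lambda\in I$, the bracket in \eqref{eq:alpha} vanishes near $k_0$. Two elements of $I$ with $(\lambda-\lambda')\wedge k_0\notin\Z$ would give $\beta=0$ near $k_0$. So $I$ lies in a coset of a proper subgroup of $\Lambda$, and its complement has density at least $1/2$.

The support of $\beta$ is $\Lambda$-periodic, so we may assume $Q(k_0)\in\Z$. Then $\Lambda\setminus I=\{\lambda:B(k_0,\lambda)\in\Z\}$ is a subgroup of index at most two. Hence $2B(k_0,\lambda)\in\Z$ for all $\lambda\in\Lambda$. Also $3\,\lambda\wedge k_0=B(k_0,\sqrt3J\lambda)$ is rational. Lemma~\ref{lem:arith} gives $\lambda\wedge k_0\in\Z$ for all $\lambda$. This means $k_0\in\Lambda$, a contradiction.

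\step{Step 2. The germ at the origin.}
Near $0$, the distribution $\beta=-\beta^\sharp$ is a combination of derivatives of $\delta_0$. For the six points $\lambda$ with $Q(\lambda)=1$, formula \eqref{eq:alpha} gives
\[
\big(B(k,\lambda)+Q(k)\big)\big(1-e^{2\pi i\lambda\wedge k}\big)\beta=0\quad\text{near }0 .
\]
Suppose that $\beta$ has order $d\ge2$, with top-order part $\beta_d$. The terms of order $d-2$ give $\operatorname{Im}(\bar\lambda^2k^2)\beta_d=0$, in complex notation. Varying $\lambda$, we obtain $k^2\beta_d=\bar k^2\beta_d=0$. Therefore $\beta_d$ is a multiple of $\partial_k\partial_{\bar k}\delta_0$.

Thus the germ of $\beta$ lies in the complex span of $\delta_0,\partial_1\delta_0,\partial_2\delta_0,\Delta\delta_0$. The condition $\beta^\sharp=-\beta$ leaves four real dimensions. By Step 1 and \eqref{eq:quasi}, the germ determines $\beta$, hence $\bar Uv$, hence $v$.
\end{proof}

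\section{From the defect field to a single crystal}\label{sec:stab}

For bounded $u\in\LL$ we measure the local distance to $\MM$ by
\[
d_u(x)=\min_{U\in\MM}\|u-U\|_{L^\infty(B(x,2))},\qquad
D_u(x)=\min_{U\in\MM}\sup_y\jb{x-y}^{-10}|u(y)-U(y)| .
\]
Then $d_u\lesssim D_u$, and $D_u(x)\lesssim\jb{x-x'}^{10}D_u(x')$.

\subsection{Local stability}

\begin{lemma}\label{lem:local}
For every $\eta>0$ there is $C_\eta$ such that every bounded $u\in\LL$ satisfies
\[
d_u(x)\le C_\eta\Big(\int\jb{x-y}^{-20}|F(u)(y)|^2dy\Big)^{1/2}+\eta D_u(x).
\]
\end{lemma}

\begin{proof}
By magnetic translation we take $x=0$. Write $\|F(u)\|$ for the weighted norm. Suppose that a sequence $u_n$ satisfies
\begin{equation}\label{eq:contra}
d_n:=d_{u_n}(0)>n\|F(u_n)\|+\eta D_{u_n}(0).
\end{equation}

\step{Step 1. The sequence approaches $\MM$.}
By \eqref{eq:phi}, $|u_n(y)|^2\lesssim1+\jb y^{10}\|F(u_n)\|$. Hence $d_n\lesssim1+\|F(u_n)\|$, and \eqref{eq:contra} forces $\|F(u_n)\|\to0$. A subsequence converges locally uniformly, with a common polynomial bound. The limit $U\in\LL$ has $F(U)=0$, so $U\in\MM$ by Theorem~\ref{thm:liouville}. Thus $d_n\to0$.

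\step{Step 2. Linearization.}
Let $U_n\in\MM$ attain $d_n$. Then $U_n\to U$. We have $D_{u_n}(0)<d_n/\eta$. Comparing the two minimizing states by Lemma~\ref{lem:manifold}, we find that $v_n=(u_n-U_n)/d_n$ satisfies $|v_n(y)|\le C(\eta)\jb y^{10}$. So along a subsequence $v_n\to v\in\LL$ locally uniformly.

The map $F$ is quadratic and $F(U_n)=0$. Hence $F(u_n)/d_n$ converges pointwise to the derivative of $F$ at $U$ in the direction $v$. This derivative vanishes by \eqref{eq:contra}. Theorem~\ref{thm:linear} gives $v=\xi U$ for some $\xi$ in the Lie algebra of $\mathfrak G$. But then $u_n-\exp(d_n\xi)U_n=o(d_n)$ on $B_2$, which contradicts the definition of $d_n$.
\end{proof}

Summing this estimate removes the last term. The resulting inequality needs no smallness assumption.

\begin{proposition}[Uniform stability]\label{prop:weighted}
Let $\omega>0$ be integrable, with $\omega(x)\le C_\omega\jb{x-y}^6\omega(y)$ for all $x,y$. Then every bounded $u\in\LL$ satisfies
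\[
\int\omega D_u^2\le C\int\omega|F(u)|^2,
\]
where $C$ depends only on $C_\omega$.
\end{proposition}

\begin{proof}
For $z\in\Z^2$ let $U_z$ attain $d_u(z)$. If $z,z'$ are neighbors, then $|U_z-U_{z'}|\le d_u(z)+d_u(z')$ on $B(z,1)$.

Given $x\in\Z^2$ and $y\in\R^2$, join $x$ to a grid point nearest to $y$ by a shortest grid path $(z_i)$. Lemma~\ref{lem:manifold}, applied at each step, gives
\[
|u(y)-U_x(y)|\lesssim\jb{x-y}^3\max_id_u(z_i).
\]
Since $\jb{x-z_i}\lesssim\jb{x-y}$, we obtain $D_u(x)^2\lesssim\sum_z\jb{x-z}^{-14}d_u(z)^2$. Multiply by $\omega(x)$, sum over $x$, and apply Lemma~\ref{lem:local}:
\[
\sum_{\Z^2}\omega D_u^2\lesssim\sum_{\Z^2}\omega d_u^2\lesssim C_\eta^2\int\omega|F(u)|^2+\eta^2\sum_{\Z^2}\omega D_u^2 .
\]
The last sum is finite and is absorbed for small $\eta$. It is comparable to $\int\omega D_u^2$.
\end{proof}

We note a consequence for magnetic tori, which is not used later.

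\begin{corollary}[Local order on every torus]\label{cor:torus}
Let $u\in\LL$ have a doubly periodic density of mean one. Then $\mean D_u^2\le C(\mean|u|^4-b)$, where $C$ does not depend on the period lattice.
\end{corollary}

\begin{proof}
Here $a_u=\sum a_k\delta_k$ with $a_0=1$, and $\mean|u|^4-b=\sum_{k\ne0}h(k)|a_k|^2$ by \cite[(4.2)]{Cheng}. Parseval's identity and Lemma~\ref{lem:split} give
\[
\mean|F(u)|^2=\sum_{k\ne0}\big(\hat\varphi^2G+m^2|S|^2\big)(k)\,|a_k|^2\lesssim\sum_{k\ne0}h(k)|a_k|^2 .
\]
Apply Proposition~\ref{prop:weighted} with $\omega=\jb{x/r}^{-6}$ and let $r\to\infty$.
\end{proof}

\subsection{Global order}
We use the rigidity estimate \cite[Theorem 3.1]{FJM}. For a disk $\BB$ and $\Phi\in H^1(\BB;\R^2)$, it provides $O\in SO(2)$ with
\[
\|\nabla\Phi-O\|_{L^2(\BB)}\le C\|\dist(\nabla\Phi,SO(2))\|_{L^2(\BB)} .
\]
By scaling, $C$ is the same for all disks. Write $\BB_s=\{\rho_*\ge s\}$.

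\begin{proposition}[One lattice]\label{prop:global}
There is a constant $C_0$ with the following property. Let $q\in\LL$ be bounded, and suppose that $\int\rho_*^2D_q^2\le\epsilon^2$ with $R^{-1/2}\le\epsilon\le1/(4C_0)$. Then $D_q\lesssim1$ on $\BB=\BB_{C_0\epsilon}$. Moreover, there is $U\in\MM$ such that
\[
\delta(x)=\min_{\theta\in\R}\|q-e^{i\theta}U\|_{L^\infty(B(x,2))}
\]
satisfies
\[
\sup_\BB\rho_*\delta\lesssim\epsilon\sqrt{\log R},\qquad\int_\BB\rho_*^2\delta^2\lesssim\epsilon^2R^2 .
\]
\end{proposition}

\begin{proof}
\step{Step 1. A global chart.}
Consider the points $z\in\Z^2$ for which $B(z,2)$ meets $\BB$. The function $\rho_*$ is comparable to $\rho_*(z)$ on $B(z,3)$, so
\[
D_q(z)\lesssim\epsilon/\rho_*(z)\lesssim1/C_0 .
\]
Fix $U_0\in\MM$, and let $U_z$ attain $D_q(z)$. Then $|U_z|=|U_0|\circ\gamma_z$ for a rigid motion $\gamma_z$. This motion is determined up to the discrete group of orientation-preserving symmetries of $|U_0|$. On any unit disk, two different representatives are at least a fixed distance $c$ apart in the uniform norm.

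Suppose that $B(z,2)$ meets $B(z',2)$. By Lemma~\ref{lem:manifold}, applied at $z$, some representative $\gamma_{z'}$ lies within $CD_q(z)$ of $\gamma_z$ on $B(z,10)$. For large $C_0$ it is unique, and these choices are compatible on triple intersections. Since $\BB$ is simply connected, we can choose all the $\gamma_z$ compatibly.

Let $\chi(\cdot-z)$ be a smooth partition of unity with $\supp\chi\subset B_1$. Put $\Phi=\sum_z\chi(\cdot-z)\gamma_z$. Then
\begin{equation}\label{eq:chart}
|\Phi-\gamma_z|+|\nabla\Phi-\nabla\gamma_z|\lesssim D_q(z)\quad\text{on }\BB\cap B(z,2).
\end{equation}

\step{Step 2. Rigidity on nested disks.}
Let $s=2^jC_0\epsilon\le1/2$, with $j\ge0$. By \eqref{eq:chart} and the rigidity estimate, there is a rigid motion $\gamma^s$ such that $\Phi-\gamma^s$ has mean zero on $\BB_s$ and
\[
\|\nabla(\Phi-\gamma^s)\|_{L^2(\BB_s)}\lesssim\epsilon/s .
\]
By \eqref{eq:chart}, the same bound holds in $L^\infty(\BB_s)$. We now use the Sobolev--Poincar\'e inequality and the potential estimate \cite[Lemma 7.16]{GT}, which gives
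\[
|\Phi-\gamma^s|(x)\lesssim\int_{\BB_s}\frac{|\nabla(\Phi-\gamma^s)(y)|}{|x-y|}\,dy .
\]
The result is that, in norms over $\BB_s$,
\begin{equation}\label{eq:nested}
\|\nabla(\Phi-\gamma^s)\|_\infty+R^{-1/2}\|\Phi-\gamma^s\|_4+(\log R)^{-1/2}\|\Phi-\gamma^s\|_\infty\lesssim\epsilon/s .
\end{equation}
The $L^4$ bound shows that the affine map $\gamma^s-\gamma^{2s}$ is $O(\epsilon/s)$ on all of $B_R$. Let $\gamma$ be the motion that belongs to the largest $s$. Summing a geometric series, we see that \eqref{eq:nested} holds for every $s$ with $\gamma$ in place of $\gamma^s$.

\step{Step 3. Conclusion.}
Choose $U\in\MM$ with $|U|=|U_0|\circ\gamma$. Let $x\in\BB$, and let $z$ be a nearest grid point. The motion $\gamma_z^{-1}\gamma$ lifts to an element of $\mathfrak G$ that maps $U_z$ to a unimodular multiple of $U$. Working in coordinates centered at $z$, we get
\[
\delta(x)\lesssim D_q(z)+\sup_{B(z,1)}|\gamma_z-\gamma|\lesssim|\Phi(x)-\gamma(x)|+\epsilon/\rho_*(x).
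\]
The uniform bound now follows from \eqref{eq:nested}. The annulus $\BB_s\setminus\BB_{2s}$ has area $\pi sR^2$. By H\"older's inequality, it contributes $O(\sqrt s\,\epsilon^2R^2)$ to $\int\rho_*^2|\Phi-\gamma|^2$. These contributions are summable.
\end{proof}

\section{The energy in the lowest Landau level}\label{sec:energy}

Define
\[
\GG(u)=\int|u|^4-2b\int\Big(1-\frac{|x|^2}{R^2}\Big)|u|^2+b\int\rho_*^2 .
\]
Since $\int\rho_*^2=\pi R^2/3$, every competitor satisfies
\begin{equation}\label{eq:EG}
E_R(u)=\tfrac{2\pi}3bR^2+M\|Au\|_2^2+\GG(u).
\end{equation}
In this section $p\in\LL\cap\Sigma$. We write
\[
\rho=|p|^2,\qquad Y=\|\varphi*\rho-\rho_*\|_2,\qquad f=W_S[p],\qquad V=(|x|^2/R^2-1)_+ .
\]
The vector field $f$ is real. By \eqref{eq:quartic} and Lemma~\ref{lem:split}, $\int|p|^4=b\|\varphi*\rho\|_2^2+\ip f{\check m*f}$. Convolution with $\varphi$ increases the second moment of $\rho$ by $(2\Gamma/b)\|p\|_2^2$. This gives the exact splitting
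\begin{equation}\label{eq:split}
\GG(p)=\ip f{\check m*f}+bY^2+2b\int V\,\varphi*\rho-2\pi\Gamma\,\frac{\|p\|_2^2}M .
\end{equation}
The first three terms are nonnegative, and the last is of order one. We will show that the slope of the profile forces the first term to cancel the last.

\subsection{Removing the profile}
Let $T=(\log R)^{1/3}$. Fix a smooth nondecreasing function $\theta$ with $\theta(s)=1$ for $s\le1/2$ and $\theta(s)=s$ for $s\ge2$. Set
\[
\varrho=\frac TR\,\theta\Big(\frac RT\Big(1-\frac{|x|^2}{R^2}\Big)\Big),\quad t=R\varrho,\quad X=\nabla\log\varrho,\quad\nu=\varrho\,\jb{\dist(x,B_R)}^{-2}.
\]
Then $\varrho=\rho_*$ where $\rho_*\ge2T/R$, and $t\ge T$ is comparable to $T+(R-|x|)_+$. The field $X$ is supported in $B_R$, and $\rho_*\lesssim\nu$. For $j\le3$ we have
\[
|\nabla^j\varrho|\lesssim\varrho\,t^{-j},\qquad t(x)\lesssim\jb{x-y}t(y),\qquad\nu(x)\lesssim\jb{x-y}^3\nu(y).
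\]
Integration in polar coordinates gives
\begin{equation}\label{eq:ints}
\begin{gathered}
\int_{B_R}t^{-2}\lesssim R,\qquad\int_{B_R}t^{-1}\lesssim R\log R,\qquad\int|\nabla\varrho|^2=2\pi+O(\vartheta),\\
\int t^{-3}\nu^2+\int_{\R^2\setminus B_R}\nu^2+\int\frac{\nu^2}{\varrho^2}(\varrho-\rho_*)^2\lesssim\vartheta .
\end{gathered}
\end{equation}

The normalized state is $q=P(\varrho^{-1/2}p)$, a bounded element of $\LL$. We attach to $p$ the quantities
\begin{gather*}
f_X=\sum_jX_jW_{S_j}[p],\qquad\XX=\ip{f-f_X}{\check m*(f-f_X)}+Y^2,\qquad Z=\|\nu D_q\|_2+Y,\\
n=\jb\cdot^{-3}*|\varphi*\rho-\rho_*|,\qquad\mu=\nu+n,\qquad\mathsf e=\varrho D_q+n+R^{-1}.
\end{gather*}
Here $f_X$ is the part of $f$ caused by the slope of the profile. The function $\mu$ bounds the local size of $p$, and $\mathsf e$ will bound the local error.

We have $\|n\|_2+\|n\|_\infty\lesssim Y$. By \eqref{eq:phi}, $|p|^2\lesssim\mu$. Also $\mu(y)\lesssim\jb{x-y}^3\mu(x)$, so $|\ZZ[p]|\lesssim\mu^j$ for every local form of degree $2j$. Here and below the constants may depend on the fixed form $\ZZ$.

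From \eqref{eq:ints} and $t^{-2}\mu\mathsf e\le R^{-1}t^{-1}\mathsf e+t^{-2}\mathsf e^2$ on $B_R$, we obtain
\begin{equation}\label{eq:errors}
\begin{gathered}
\|t^{-1}\mathsf e\|_{L^2(B_R)}\lesssim T^{-1}Z+R^{-1/2},\qquad\|t^{-2}\mu\|_2\lesssim\sqrt\vartheta+Y,\\
\int_{B_R}t^{-2}\mu\,\mathsf e+\int t^{-3}\mu^2\lesssim\mathcal R:=R^{-1/2}Z+T^{-2}Z^2+\vartheta .
\end{gathered}
\end{equation}

\begin{lemma}[Comparison with a lattice]\label{lem:compare}
Let $x\in B_R$, and let $U^x\in\MM$ attain $D_q(x)$. Then
\begin{equation}\label{eq:pq}
|p(y)-\varrho(x)^{1/2}q(y)|\lesssim\jb{x-y}^C\,t(x)^{-1}\mu(x)^{1/2}.
\end{equation}
For every local form of degree $2j$, at the point $x$,
\[
\big|\ZZ[p]-\varrho^j\ZZ[U^x]\big|\lesssim\mu^{j-1}\mathsf e .
\]
\end{lemma}

\begin{proof}
The difference in \eqref{eq:pq} is the projection of $(1-\varrho(x)^{1/2}\varrho^{-1/2})p$. The first factor is $O(\jb{x-y}^C/t(x))$ at $y$, and $P$ has a Gaussian kernel. This proves \eqref{eq:pq}.

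Up to powers of $\jb{x-y}$, both $p$ and $\varrho(x)^{1/2}U^x$ are $O(\mu^{1/2})$. Their difference is $O(\varrho^{1/2}D_q+t^{-1}\mu^{1/2})$. If $n(x)\le\varrho(x)$, then $\mu\le2\varrho$, and the two forms differ by $O(\mu^{j-1}(\varrho D_q+R^{-1}))$. Otherwise each of them is $O(\mu^j)=O(\mu^{j-1}n)$.
\end{proof}

\begin{lemma}[Control of the local distance]\label{lem:Z}
We have $Z^2\lesssim\XX+\vartheta$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:mod} with $\beta=\varrho^{-1/2}$. Here $|r_x|\lesssim\varrho^{-1}t^{-2}\jb y^C\jb{y'}^C$, so
\[
\varrho\,W_\zeta[q]=W_\zeta[p]-\sum_jX_jW_{\zeta_j}[p]+O(t^{-2}\mu).
\]
Since $|\nabla X|\lesssim t^{-2}$, we also have
\begin{equation}\label{eq:comm}
\check m*f_X=\sum_jX_jW_{mS_j}[p]+O(t^{-2}\mu).
\end{equation}
Taking $\zeta=\zeta^\circ$ and $\zeta=mS$, we find that the two components of $\varrho F(q)$ are
\begin{align*}
&(\varphi*\rho-\rho_*)+(\rho_*-\varrho)-\sum_jX_jW_{\zeta^\circ_j}[p]+O(t^{-2}\mu),\\
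&\check m*(f-f_X)-\sum_jX_jW_{m_jS}[p]+O(t^{-2}\mu).
\end{align*}
The symbols $\zeta_j^\circ$ and $m_jS$ vanish on every rotated copy of $\Lambda$. By \eqref{eq:means} and Lemma~\ref{lem:compare}, both sums over $j$ are $O(t^{-1}\mathsf e\,\mathbf1_{B_R})$. Since $m$ is bounded, $\|\check m*(f-f_X)\|_2^2\lesssim\XX$.

Proposition~\ref{prop:weighted} with $\omega=\nu^2$, together with \eqref{eq:ints} and \eqref{eq:errors}, gives
\[
Z\lesssim\|\nu F(q)\|_2+Y\lesssim\sqrt\XX+\sqrt\vartheta+T^{-1}Z .
\]
The last term is finite and is absorbed for large $R$.
\end{proof}

\subsection{Cancellation of the term of order one}

\begin{proposition}[Coercivity]\label{prop:coercive}
If $\big|\|p\|_2^2-M\big|\le R$, then
\[
cZ^2-C\vartheta\le\GG(p)\le C\XX+2b\int V\,\varphi*\rho+C\vartheta .
\]
\end{proposition}

\begin{proof}
We complete the square:
\begin{equation}\label{eq:square}
\ip f{\check m*f}=\ip{f-f_X}{\check m*(f-f_X)}+2\ip{\check m*f}{f_X}-\ip{f_X}{\check m*f_X}.
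\end{equation}
We will evaluate the last two terms as if $p$ were locally a lattice state.

\step{Step 1. Averaging.}
Let $\ZZ$ be a local form of degree four that has the same mean $\mathsf z$ on all elements of $\MM$. Let $\psi$ be supported in $B_R$, with $|\psi|\lesssim t^{-2}$ and $|\nabla\psi|\lesssim t^{-3}$. We claim that
\begin{equation}\label{eq:average}
\int\psi\,\ZZ[p]=\mathsf z\int\psi\varrho^2+O(\mathcal R).
\end{equation}
Indeed, $|\psi-\varphi*\psi|\lesssim t^{-3}$. So replacing $\ZZ$ by the local form $\varphi*\ZZ$ costs $O(\int t^{-3}\mu^2)$. By \eqref{eq:phi} and Lemma~\ref{lem:compare}, $\varphi*\ZZ[p]=\mathsf z\varrho^2+O(\mu\mathsf e)$ on $B_R$. Now use \eqref{eq:errors}.

\step{Step 2. The quadratic term.}
By \eqref{eq:means} and Lemma~\ref{lem:split}(3), the form $W_{S_i}\cdot W_{mS_j}$ has mean $\Gamma\delta_{ij}$ on $\MM$. Using \eqref{eq:comm}, and then \eqref{eq:average} with $\psi=X_iX_j$, we get
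\[
\ip{f_X}{\check m*f_X}=\Gamma\int|X|^2\varrho^2+O(\mathcal R)=\Gamma\int|\nabla\varrho|^2+O(\mathcal R).
\]

\step{Step 3. The cross term is a divergence.}
We have $2\ip{\check m*f}{f_X}=\sum_j\int X_j\,\ZZ_{\Theta_j}[p]$, where
\[
\Theta_j(k,k')=(mS)(k)\cdot S_j(k')+(mS)(k')\cdot S_j(k).
\]
Since $mS$ is odd and $S_j$ is even, $\Theta_j$ vanishes on $\{k+k'=0\}$. By Hadamard's lemma,
\[
\Theta_j=\sum_l2\pi i(k+k')_l\,\Theta_{jl}
\]
with Schwartz functions $\Theta_{jl}$. Thus $\ZZ_{\Theta_j}=\sum_l\partial_l\ZZ_{\Theta_{jl}}$.

Differentiate the last display in $k_l$ at a point $(\lambda,-\lambda)$ with $\lambda\in\Lambda_U$. As $S(\pm\lambda)=0$, we obtain $\Theta_{jl}(\lambda,-\lambda)=(mS_l\cdot S_j)(\lambda)$. Hence $\ZZ_{\Theta_{jl}}$ has mean $\Gamma\delta_{jl}$ on $\MM$. We integrate by parts and apply \eqref{eq:average} with $\psi=\partial_lX_j$:
\[
2\ip{\check m*f}{f_X}=-\Gamma\int\varrho^2\operatorname{div}X+O(\mathcal R)=2\Gamma\int|\nabla\varrho|^2+O(\mathcal R).
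\]

\step{Step 4. Conclusion.}
By \eqref{eq:ints}, the last two terms of \eqref{eq:square} add up to $2\pi\Gamma+O(\mathcal R)$. The constant cancels in \eqref{eq:split}, and
\[
\GG(p)=\XX+(b-1)Y^2+2b\int V\,\varphi*\rho+O(\mathcal R).
\]
For large $R$, Lemma~\ref{lem:Z} bounds the error by $\frac12\XX+C\vartheta$. Since $b>1$, both inequalities follow, the first by Lemma~\ref{lem:Z} again.
\end{proof}

\subsection{The trial state}

\begin{lemma}\label{lem:trial}
Let $U\in\MM$ and $p_0=P(\rho_*^{1/2}U)$. Then $\|p_0\|_2^2=M+O(\log R)$. If $c_0=1+O(R^{-2}\log R)$ is real, then $p=c_0p_0$ satisfies $\XX\lesssim\vartheta$ and $\GG(p)\le C\vartheta$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:mod} with $\beta=\rho_*^{1/2}$. Put $d=\jb{|x|-R}$ and $\ell=1+|y|+|y'|$, and let $|x|\ne R$.

If $\ell\le d/4$, then $|r_x|\lesssim\ell^2/(Rd)$ for $x\in B_R$ by Taylor's formula, and $r_x=0$ for $x\notin B_R$. If $\ell>d/4$, then each term of $r_x$ is $O(\ell/R)$. Therefore
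\[
W_\zeta[p_0]=\rho_*W_\zeta[U]+\sum_j\partial_j\rho_*W_{\zeta_j}[U]+O(e_0),\qquad
e_0=\begin{cases}R^{-1}d^{-1}&\text{in }B_R,\\ R^{-1}d^{-5}&\text{outside }B_R.\end{cases}
\]
We have $\int e_0\lesssim\log R$ and $\int e_0^2+\int Ve_0\lesssim R^{-1}$.

The choice $\zeta=\zeta^\circ$ gives $\varphi*|p_0|^2=\rho_*+O(e_0)$. This proves the claim on the mass, and also $Y^2+\int V\varphi*\rho\lesssim R^{-1}$ for $p=c_0p_0$. The choices $\zeta=S$ and $\zeta=S_j$ give
\[
c_0^{-2}(f-f_X)=\sum_j(\partial_j\rho_*-\rho_*X_j)W_{S_j}[U]+O\big(e_0+R^{-1}t^{-1}\mathbf1_{B_R}\big).
\]
The coefficient $\nabla\rho_*-\rho_*X$ is $O(R^{-1})$ and is supported in an annulus of area $O(RT)$. Hence $\XX\lesssim\vartheta$, and Proposition~\ref{prop:coercive} bounds $\GG(p)$.
\end{proof}

\section{Minimization and the vortex lattice}\label{sec:min}

\subsection{The higher Landau levels}
The operator $A^*A$ has the eigenvalues $4\pi n$, $n\ge0$. Let $\KK$ be its inverse on the orthogonal complement of $\LL\cap L^2$, extended by zero. The $n$-th spectral projection has kernel $L_n(\pi|x-y|^2)P(x,y)$, where $L_n$ is the Laguerre polynomial. By the generating function of the $L_n$, the kernel of $\KK$ is
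\[
\frac{P(x,y)}{4\pi}\int_0^1\Big(\frac{e^{-rs/(1-s)}}{1-s}-1\Big)\frac{ds}s,\qquad r=\pi|x-y|^2 .
\]
Its modulus is $O\big((1+r+|\log r|)e^{-r/2}\big)$.

\begin{lemma}\label{lem:sextic}
Let $p\in\LL\cap\Sigma$ satisfy $Z\lesssim1$, and put $N=|p|^2p$. Then
\[
\frac4M\ip N{\KK N}=2\sigma+O(R^{-1}).
\]
\end{lemma}

\begin{proof}
The expression $\ZZ[p]=\bar N\,\KK N$ is a local form of degree six. We compute its mean for $U\in\MM$. Among functions with the magnetic periods of $U$, the $n$-th Landau level is spanned by $(A^*)^nU$. This function has mean square $(4\pi)^nn!$, because $[A,A^*]=4\pi$. Its averaged inner product with $|U|^2U$ is
\[
\mean\big(\bar U\,A^n(|U|^2U)\big)=\mean\big(|U|^2(2\partial_{\bar z})^n|U|^2\big)=\sum_{\lambda\in\Lambda_U}(2\pi i\lambda)^nG(\lambda).
\]
Summing over $n\ge1$ with the weights $1/(4\pi n)$ gives $\mean\ZZ[U]=\sigma$, as defined in \eqref{eq:sigma}.

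Since $Z\lesssim1$, we have $\mu\lesssim1$. By \eqref{eq:phi}, Lemma~\ref{lem:compare} and \eqref{eq:ints},
\[
\int\ZZ[p]=\int\varphi*\ZZ[p]=\sigma\int_{B_R}\varrho^3+O\Big(\int_{B_R}\mathsf e+\int_{\R^2\setminus B_R}\mu^2\Big)=\frac{\pi\sigma R^2}4+O(R).\qedhere
\]
\end{proof}

Now let $u=p+v$, with $p\in\LL\cap\Sigma$, $v\in\Sigma$ and $Pv=0$. The spectral gap and interpolation give $\|v\|_2+\|v\|_4\lesssim\|Av\|_2$; see \cite[Lemma 3.1]{DFS}. For $g_n=z^ne^{-\pi|z|^2/2}$ we have $A^*g_n=2\pi\bar zg_n-2ng_{n-1}$. Hence $P(zv)=P(Av)/(2\pi)$. Since $zp\in\LL\cap L^2$, it follows that
\begin{equation}\label{eq:cross}
\begin{aligned}
\GG(u)-\GG(p)={}&\int\big(|p+v|^4-|p|^4\big)-2b\|v\|_2^2\\
&+\frac{2b}{R^2}\Big(\|zv\|_2^2+\frac1\pi\Rea\ip{zp}{Av}\Big).
\end{aligned}
\end{equation}

\subsection{The minimum energy: proof of Theorem~\ref{thm:energy}}

\begin{proof}
Write $\mathcal J(u)=E_R(u)-\frac{2\pi}3bR^2=M\|Au\|_2^2+\GG(u)$, as in \eqref{eq:EG}.

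\step{Step 1. Upper bounds.}
For the restricted problem, Lemma~\ref{lem:trial} gives $\min\mathcal J\le C\vartheta$.

For the full problem, put $N_0=|p_0|^2p_0$ and $v=-(2/M)\KK N_0$. The function $p_0$ is bounded, with $\|p_0\|_2\lesssim R$ and $\|zp_0\|_2\lesssim R^2$. Hence
\[
\|v\|_\infty\lesssim R^{-2},\qquad\|Av\|_2\lesssim R^{-1},\qquad\|zv\|_2\lesssim1 .
\]
Choose $c_0>0$ so that $u=c_0p_0+v$ has mass $M$. Then $c_0=1+O(R^{-2}\log R)$. By \eqref{eq:cross} and Lemma~\ref{lem:trial},
\[
\mathcal J(u)\le M\|Av\|_2^2+4\Rea\ip{N_0}v+C\vartheta=-\frac4M\ip{N_0}{\KK N_0}+C\vartheta .
\]
Lemmas~\ref{lem:Z} and~\ref{lem:trial} give $Z\lesssim1$ for $p_0$. So $\mathcal J(u)\le-2\sigma+C\vartheta$ by Lemma~\ref{lem:sextic}.

\step{Step 2. A priori bounds.}
Let $u$ be a competitor with $\mathcal J(u)\le2$. Put $p=Pu$, $v=u-p$ and $N=|p|^2p$. The bound $E_R(u)\lesssim R^2$ and the Gaussian kernel of $P$ give
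\[
\|Av\|_2\lesssim1,\qquad\|p\|_4^4\lesssim R^2,\qquad\|zp\|_2\lesssim R^2 .
\]
In particular $p\in\Sigma$ and $\|p\|_2^2=M+O(1)$. By convexity of $|\cdot|^4$, \eqref{eq:cross} and Proposition~\ref{prop:coercive},
\begin{equation}\label{eq:lower}
\mathcal J(u)\ge M\|Av\|_2^2+4\Rea\ip Nv-C\|Av\|_2+cZ^2-C\vartheta .
\end{equation}
Since $|p|^2\lesssim\mu\lesssim1+Z$, we have
\[
|\ip Nv|\le\|p\|_\infty\|p\|_4^2\|v\|_2\lesssim(1+Z)^{1/2}R\,\|Av\|_2 .
\]
Young's inequality in \eqref{eq:lower} then gives
\begin{equation}\label{eq:apriori}
Z\lesssim1,\qquad\|Av\|_2\lesssim R^{-1}.
\end{equation}

\step{Step 3. Lower bounds.}
Completing the square gives $M\|Av\|_2^2+4\Rea\ip Nv\ge-(4/M)\ip N{\KK N}$. By \eqref{eq:lower}, \eqref{eq:apriori} and Lemma~\ref{lem:sextic},
\[
\mathcal J(u)\ge-2\sigma+cZ^2-C\vartheta .
\]
In the restricted problem $v=0$, and $\mathcal J(u)\ge cZ^2-C\vartheta$. Together with Step 1, this proves the theorem. It also shows that, in either problem,
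\begin{equation}\label{eq:Zexcess}
Z^2\lesssim E_R(u)-\min E_R+\vartheta
\end{equation}
whenever the energy excess is at most one.
\end{proof}

\subsection{The crystal: proof of Theorems~\ref{thm:stab} and~\ref{thm:crystal}}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Put $\epsilon^2=C_2(E_R(u)-\min E_R+\vartheta)$, where $C_2$ is a large constant. If $\epsilon>1/(4C_0)$, the claim follows from $\|u\|_4^4\le E_R(u)$.

Otherwise \eqref{eq:Zexcess} gives $Y\lesssim\epsilon$ and $\int\rho_*^2D_q^2\le\epsilon^2$. Let $U$, $\BB$ and $\delta$ be given by Proposition~\ref{prop:global}. On $\BB$ we have $\varrho=\rho_*$ and $|q|\lesssim1$. By \eqref{eq:pq}, $\big||p|^2-\rho_*|q|^2\big|\lesssim\mu/t$ there. Hence
\begin{equation}\label{eq:final}
\big||p|^2-\rho_*|U|^2\big|\lesssim
\begin{cases}\rho_*\delta+R^{-1}+n&\text{on }\BB,\\ \nu+n&\text{outside }\BB.\end{cases}
\end{equation}
Outside $\BB$ we have $\nu\lesssim\epsilon$. By \eqref{eq:ints} and Proposition~\ref{prop:global}, the right side of \eqref{eq:final} has $L^2$ norm $O(\epsilon R)$. Finally, \eqref{eq:apriori} gives
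\[
\big\||u|^2-|p|^2\big\|_2\lesssim\|v\|_2+\|v\|_4^2\lesssim R^{-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crystal}]
We keep the notation of the previous proof, now with $\epsilon^2=C_2\vartheta$.

\step{Step 1. Pointwise control of $v$.}
In the restricted problem $v=0$. In the full problem,
\[
MA^*Au+\big(2|u|^2+2b|x|^2/R^2-\xi\big)u=0
\]
for a Lagrange multiplier $\xi$. Testing with $u$ gives $0\le\xi\le2E_R(u)/M\lesssim1$. Kato's inequality yields $-\Delta|u|\le C|u|$. By local boundedness of subsolutions and \eqref{eq:apriori},
\begin{equation}\label{eq:kato}
|u(x)|\lesssim\|u\|_{L^2(B(x,1))}\lesssim\mu(x)^{1/2}+R^{-1},\qquad x\in\R^2 .
\end{equation}
In particular $u$ is bounded, so $A^*Av=A^*Au=O(R^{-2})$ on $B_{2R}$. Interior elliptic estimates for $v_x$ give
\begin{equation}\label{eq:vC1}
\|v_x\|_{C^1(B_1)}\lesssim\|v\|_2+R^{-2}\lesssim R^{-1},\qquad x\in B_R .
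\end{equation}

\step{Step 2. The density.}
We have $\|n\|_\infty\lesssim\epsilon$ and $\rho_*\delta\lesssim\epsilon\sqrt{\log R}\lesssim R^{-1/2}\log R$ on $\BB$. Assertion (1) follows from \eqref{eq:final} and \eqref{eq:vC1} on $\BB$. Outside $\BB$ it follows from \eqref{eq:kato}, since $\mu\lesssim\epsilon$ there.

\step{Step 3. The vortices.}
For large $R$ we have $\mathcal O\subset\BB$. Let $x\in\mathcal O$. Then $\mu(x)\lesssim\rho_*(x)$, and $\delta(x)+t(x)^{-1}\lesssim\kappa(x)$. By \eqref{eq:pq}, there is a phase $e^{i\theta}$ for which $\rho_*(x)^{-1/2}p-e^{i\theta}U$ is $O(\kappa(x))$ on $B(x,2)$. This function belongs to $\LL$, so \eqref{eq:submean} and \eqref{eq:vC1} give
\[
\big\|\rho_*(x)^{-1/2}u_x-e^{i\theta}U_x\big\|_{C^1(B_1)}\lesssim\kappa(x)\le1/C_1,
\]
where now $U_x=T_{-x}U$.

The zeros of $U$ are simple and more than one unit apart. By compactness of $\MM$, $|U|$ is at least a constant times the distance to its zeros. Likewise, the differential of $U_x$ is uniformly invertible near its zeros in $B_1$. For large $C_1$, the inverse function theorem and the invariance of the degree give assertion (2).
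\end{proof}

\end{document}
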